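\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{{\mathcal T}(S)}
\newcommand{\D}{{\mathbf D}}
\newcommand{\Chat}{\widehat{\mathbf C}}
\newcommand{\Sw}{{\mathcal S}}
\newcommand{\WP}{{\mathrm{WP}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\re}{Re}

\title{The triangle inequality for renormalized volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}
\label{introduction}

In this note we show that the renormalized volume of quasifuchsian
manifolds becomes a metric on Teichm\"uller space after an explicit
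change of scale, which alters it by a bounded amount. Let $S$ be a
closed oriented surface of genus $g\ge 2$. Two points $X$ and $Y$ of its
Teichm\"uller space $\T$ determine a quasifuchsian manifold $Q(X,Y)$. We
write $V(X,Y)$ for its renormalized volume, normalized to vanish when
$X=Y$. This is a smooth function which differs from the volume of the
convex core by a bounded amount.

Agol \cite[Problem 5.7]{problems} asked whether $V$ is a metric on $\T$.
Masai \cite{masai} showed that it is not, for a local reason: the sum of
$V$ over a fine subdivision of a path is arbitrarily small. He also
constructed a substitute distance $d_R$, by taking a supremum of
differences of volumes. This leaves open the large-scale form of Agol's
question, namely whether $V$ is within a bounded additive error of a
metric. Work of Brock \cite{brock} and Schlenker \cite{schlenker}
compares $V$ with Weil-Petersson distance, but only up to a
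multiplicative error. We answer the large-scale question affirmatively.
Throughout the paper, we set
\[ c=3\pi|\chi(S)|=6\pi(g-1). \]

\medskip
\noindent
{\bf Theorem \ref{main}: } {\em The function
\[ d_V(X,Y)=c\,\arccosh\bigl(e^{V(X,Y)/c}\bigr) \]
is a metric on $\T$, invariant under the mapping class group, and
$V\le d_V\le V+c\log 2$.}

\medskip

Theorem \ref{main} has content at both large and small scales. At large
scales, it shows that
\[ V(X,Z)\le V(X,Y)+V(Y,Z)+6\pi(g-1)\log 2 \]
for all $X$, $Y$ and $Z$, and the linear dependence of the error on the
genus is best possible. At small scales, it shows that the obstruction
found by Masai disappears on taking a square root: $\sqrt V$ is a metric
on $\T$, and no larger power of $V$ is one. We prove these statements in
Section \ref{triangle}.

In Section \ref{applications}, we draw several consequences. The volume
of the convex core also satisfies the triangle inequality up to an
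explicit additive error, and Masai's distance is within $c\log2$ of $V$.
If $\psi$ is a pseudo-Anosov mapping class with mapping torus $M_\psi$,
then
\[ \vol(M_\psi)\le V(X,\psi X)+c\log 2 \]
for every $X\in\T$. We also obtain the sharp bound
$V\le \frac14 d_\WP^2$, and improve Schlenker's linear bound
$V\le 3\sqrt{\pi(g-1)}\,d_\WP$ by a factor of $\sqrt3$.

The proof replaces the hyperbolic manifold by harmonic forms on its
domain of discontinuity. A complex structure on $S$ gives an inner
product on the $L^2$-cohomology of the universal cover. This is an
equivariant version of the period mapping of Nag and Sullivan
\cite{nag-sullivan}, and we describe it in Section \ref{forms}. In
Section \ref{volume}, we express $V(X,Y)$ as a logarithmic determinant
built from the inner products of $X$ and $Y$. This formula is the
equivariant counterpart of known identities for a single Jordan curve.
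The Fredholm determinant of a curve and its variation were studied by
Schiffer \cite{schiffer}, and Takhtajan and Teo \cite{tt-universal}
related this determinant to the universal Liouville action. That action
was interpreted as a renormalized volume by Bridgeman, Bromberg, Vargas
Pallete and Wang \cite{bbvw}; see also Martino \cite{martino} and Luo
\cite{luo}. The limit set of a non-Fuchsian quasifuchsian group has
infinite action, so these results do not apply to it, and we give a
complete proof of the version we need.

The determinant in question is known in matrix analysis as the
$S$-divergence. Sra \cite{sra} proved that its square root is a metric
on positive matrices, and Zhang \cite{zhang} extended this to finite von
Neumann algebras. Like them, we use a comparison of singular numbers to
reduce to a scalar inequality. They conclude with Minkowski's
inequality. We use instead a sharper concavity property of $\log\cosh$,
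and it is this step which controls large volumes.

\section{Harmonic forms on the universal cover}
\label{forms}

In this section, we associate to two complex structures on $S$ a
function on an interval, which records how far apart their Hodge norms
are. We first recall the trace we use; see Atiyah \cite{atiyah} and
L\"uck \cite[\S1.1]{luck} for details.

Let $G=\pi_1(S)$. A {\em Hilbert $G$-module} is a Hilbert space with a
unitary action of $G$ which is equivariantly isometric to a closed
invariant subspace $W$ of $\ell^2(G)\otimes K$, for some Hilbert space
$K$. Let $P$ be the orthogonal projection onto $W$, and let $1_K$ be the
projection onto the copy of $K$ indexed by the identity. The {\em trace}
of a positive equivariant operator $T$ on $W$ is
$\tr T=\Tr(1_KTP1_K)$. It does not depend on the embedding. If the {\em
dimension} $\tr 1$ of $W$ is finite, then $\tr$ extends to a finite,
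faithful, normal trace on the von Neumann algebra of all bounded
equivariant operators on $W$.

In this case, the trace is unchanged if we pass to an equivalent
invariant inner product on $W$. Indeed, such an inner product has the
form $\langle Cu,Cv\rangle$ with $C$ positive, invertible and
equivariant, and the new trace of $T$ is $\tr(CTC^{-1})=\tr T$.

Suppose that $G$ acts conformally, freely, properly discontinuously and
cocompactly on a possibly disconnected Riemann surface $\Omega$, with
relatively compact fundamental domain $F$. Let $L^2(\Omega)$ be the
space of complex $1$-forms $\alpha$ of finite {\em energy}
$\int\alpha\wedge*\overline\alpha$. Then
$L^2(\Omega)=\ell^2(G)\otimes L^2(F)$. The following standard lemma
computes traces locally.

\begin{lemma}\label{local}
Let $W$ be a closed invariant subspace of $L^2(\Omega)$, with orthogonal
projection $P$ and orthonormal basis $\{e_n\}$. Let $B$ be a bounded
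invariant field of Hermitian endomorphisms of the complexified cotangent
bundle of $\Omega$. If $B\ge0$, or if $W$ has finite dimension as a
Hilbert $G$-module, then
\[ \tr(PB|_W)=\sum_n\int_F Be_n\wedge *\overline{e_n}. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{local}]
Suppose that $B\ge0$, and let $\|\cdot\|_2$ denote the Hilbert-Schmidt
norm. Since $B^{1/2}P$ is equivariant,
\begin{align*}
\tr(PB|_W)=\|B^{1/2}P1_F\|_2^2
&=\sum_{\gamma\in G}\|1_{\gamma F}B^{1/2}P1_F\|_2^2\\
&=\sum_{\gamma\in G}\|1_FB^{1/2}P1_{\gamma^{-1}F}\|_2^2
=\|1_FB^{1/2}P\|_2^2,
\end{align*}
and the last quantity is the required sum. If $W$ has finite dimension,
we write $B$ as a difference of two positive fields and subtract.
\end{proof}

From now on, $X$, $Y$ and $Z$ denote smooth complex structures on $S$
compatible with its orientation, as well as the points of $\T$ which
they represent. Let $E_X$ be the energy defined by $X$ on the $1$-forms
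of the universal cover $\widetilde S$. Since $S$ is compact, any two of
these energies are equivalent. Let $\mathcal Z$ be the space of forms of
finite energy which are closed in the sense of distributions, let
$\mathcal B$ be the closure of $dC_c^\infty(\widetilde S)$, and set
\[ H={\mathcal Z}/{\mathcal B}. \]
None of these spaces depends on $X$.

The orthogonal complement of $\mathcal B$ in $\mathcal Z$ with respect
to $E_X$ is the space ${\mathcal H}_X$ of $X$-harmonic forms of finite
energy. Identifying $H$ with ${\mathcal H}_X$ gives the {\em Hodge inner
product} $q_X$ on $H$, and makes $H$ a Hilbert $G$-module. The space
${\mathcal H}_X$ is the sum of its holomorphic and antiholomorphic
parts, and the Bergman density of the disk is $1/4\pi$ times the
hyperbolic area form. So, Lemma \ref{local} with $B=1$ shows that $H$
has dimension $2g-2$.

Define the operator $A_{XY}$ on $H$ by
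\[ q_X(u,v)=q_Y(u,A_{XY}v). \]
It is bounded, invertible and equivariant, and it is positive with
respect to both $q_X$ and $q_Y$. The {\em distortion function} $r_{XY}$
is the non-increasing function on $(0,2g-2)$, unique almost everywhere,
such that
\[ \tr f\bigl(\tfrac12\log A_{XY}\bigr)=\int_0^{2g-2}f(r_{XY}(t))\,dt \]
for every continuous function $f$.

\begin{lemma}\label{symmetry}
For almost every $t$, we have
$r_{XY}(t)=-r_{XY}(2g-2-t)=r_{YX}(t)$. In particular, $r_{XY}\ge0$ on
$(0,g-1)$. Moreover,
\[ \tr\log\frac{1+A_{XY}}2=2\int_0^{g-1}\log\cosh r_{XY}(t)\,dt. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{symmetry}]
The pairing $\int\alpha\wedge\overline\beta$ on $\mathcal Z$ vanishes if
either form lies in $\mathcal B$, so it defines a pairing $\omega$ on
$H$. The Hodge star preserves ${\mathcal H}_X$, and so defines a bounded
equivariant operator $J_X$ on $H$ with $J_X^2=-1$ and
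$q_X(u,v)=\omega(u,J_Xv)$. It follows that $A_{XY}=J_Y^{-1}J_X$, and
hence that
\[ J_YA_{XY}J_Y^{-1}=J_XJ_Y^{-1}=J_X^{-1}J_Y=A_{XY}^{-1}=A_{YX}. \]
Thus, $\log A_{XY}$ is conjugate to $-\log A_{XY}=\log A_{YX}$, which
proves the first assertion. The last one follows from this symmetry and
the identity $\log\frac{1+e^{2r}}2=r+\log\cosh r$.
\end{proof}

\section{Renormalized volume and harmonic forms}
\label{volume}

In this section, we compute $V(X,Y)$ from the distortion function, by
comparing first variations.

We begin with Bers' construction of $Q(X,Y)$. Use $Y$ to identify
$\widetilde S$ with the unit disk $\D$, and $G$ with a Fuchsian group.
Let $w$ be a quasiconformal homeomorphism of $\Chat$, fixing $\infty$,
whose Beltrami coefficient is that of $X$ on $\D$ and is zero elsewhere.
Then $\Gamma=wGw^{-1}$ is quasifuchsian and
$Q(X,Y)={\mathbf H}^3/\Gamma$. The limit set of $\Gamma$ has zero area,
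and its complement $\Omega$ has two components $\Omega_+=w(\D)$ and
$\Omega_-$. The map $w$ identifies $(\widetilde S,X)$ conformally with
$\Omega_+$, and $z\mapsto w(1/\bar z)$ identifies $(\widetilde S,Y)$
anticonformally with $\Omega_-$. Both identifications preserve energy.

The Schwarzian derivative $\Sw f$ of a Riemann map $f:\D\to\Omega_+$
descends to a holomorphic quadratic differential $\phi$ on $X$. By the
chain rule, the lift of $\phi$ to $\Omega_+$ is $-\Sw h\,dz^2$, where
$h=f^{-1}$.

We will not need the definition of renormalized volume, only the
following characterization. The variational formula is due to Takhtajan
and Teo \cite{tt-liouville} and to Krasnov and Schlenker \cite{ks}. We
use the normalization of Bridgeman, Brock and Bromberg \cite[\S3]{bbb}.

\begin{theorem}\label{variation}
The function $V$ is smooth on $\T\times\T$ and vanishes on the diagonal.
If $X_t$ is a smooth path of complex structures whose Beltrami
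coefficient with respect to $X=X_0$ is $t\mu+O(t^2)$, then
\[ \frac{d}{dt}\Big|_{t=0}V(X_t,Y)=\re\int_X\phi\,\mu\;dx\,dy. \]
\end{theorem}

We next realize the inner product $q_X+q_Y$ on the Riemann sphere. Let
${\mathcal Z}(\Chat)\subset L^2(\Omega)$ be the space of forms of finite
energy which are closed on all of $\Chat$. It contains the closure
${\mathcal B}(\Omega)$ of $dC_c^\infty(\Omega)$. Let $W$ be the
orthogonal complement of ${\mathcal B}(\Omega)$ in
${\mathcal Z}(\Chat)$.

\begin{lemma}\label{gluing}
Assign to $u\in H$ the form on $\Omega$ which is the $X$-harmonic
representative of $u$ on $\Omega_+$ and the $Y$-harmonic representative
of $u$ on $\Omega_-$. This defines an equivariant isometry from
$(H,q_X+q_Y)$ onto $W$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{gluing}]
An element $\alpha$ of $L^2(\Omega)$ is a pair $(\alpha_+,\alpha_-)$ of
forms on $\widetilde S=\D$, and its energy is
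$E_X(\alpha_+)+E_Y(\alpha_-)$. We claim that
$\alpha\in{\mathcal Z}(\Chat)$ if and only if $\alpha_+$ and $\alpha_-$
are closed and $\alpha_+-\alpha_-\in{\mathcal B}$.

On the sphere, and on the disk, the closed forms of finite energy are
the differentials of functions in the Sobolev space $W^{1,2}$. This
class of forms on the sphere is preserved by quasiconformal maps, so we
may replace $\alpha$ by $w^*\alpha$. This form equals $\alpha_+$ inside
the unit circle and the reflection of $\alpha_-$ outside. Given
$u_+,u_-\in W^{1,2}(\D)$, the function which equals $u_+$ inside the
circle and the reflection of $u_-$ outside lies in $W^{1,2}(\Chat)$
exactly when the boundary values agree, that is, when
$u_+-u_-\in W_0^{1,2}(\D)$. Since ${\mathcal B}=dW_0^{1,2}(\D)$, the
claim follows.

As ${\mathcal B}(\Omega)={\mathcal B}\oplus{\mathcal B}$, we conclude
that $W$ consists of the pairs in ${\mathcal H}_X\oplus{\mathcal H}_Y$
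whose two members represent the same class in $H$.
\end{proof}

The Schwarzian derivative appears in the reproducing kernel of $W$. The
computation is a form of the classical relation, due to Bergman and
Schiffer, between the Schwarzian and the Green's function.

\begin{lemma}\label{kernel}
Let $\{e_n\}$ be an orthonormal basis of $W$, and write
$e_n=a_n\,dz+b_n\,d\bar z$ on $\Omega_+$. Then
$\sum(|a_n|^2+|b_n|^2)$ is locally bounded on $\Omega_+$, and
\[ \sum_n a_n(z)\overline{b_n(z)}=\frac1{24\pi}\,\Sw h(z). \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{kernel}]
The forms in $W$ are harmonic on $\Omega_+$, so $a_n$ and
$\overline{b_n}$ are holomorphic. By the mean value property, evaluation
of either coefficient at $z$ is a linear functional on $W$ whose norm is
locally bounded in $z$. This gives the first assertion.

Consider the Green's functions of the plane and of $\Omega_+$,
\[ N_1(z,\zeta)=-\frac1{2\pi}\log|z-\zeta|,\qquad
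N_0(z,\zeta)=-\frac1{2\pi}\log
\left|\frac{h(z)-h(\zeta)}{1-h(z)\overline{h(\zeta)}}\right|. \]
Their difference $k=N_1-N_0$ is smooth on $\Omega_+\times\Omega_+$, and
\[ \partial_z\partial_\zeta k(z,\zeta)=\frac1{4\pi}\left(
\frac{h'(z)h'(\zeta)}{(h(z)-h(\zeta))^2}-\frac1{(z-\zeta)^2}\right). \]
On the diagonal, the expression in parentheses equals
$\frac16\Sw h(z)$. So, it suffices to prove that
\begin{equation}\label{offdiagonal}
\sum_n a_n(z)\overline{b_n(\zeta)}=\partial_z\partial_\zeta k(z,\zeta).
\end{equation}

Let $\eta\in C_c^\infty(\Omega_+)$ and let $\sigma=\eta\,d\bar z$, whose
Euclidean divergence is $2\partial_z\eta$. Writing $dm$ for Lebesgue
measure, set
\[ u_j(z)=-2\int N_j(z,\zeta)\,\partial_\zeta\eta(\zeta)\,dm(\zeta),
\qquad j=0,1. \]
Both functions solve $\Delta u=\operatorname{div}\sigma$. Since
$\partial_\zeta\eta$ has integral zero, $u_1$ extends smoothly to
$\Chat$. Hence, $du_1$ is the orthogonal projection of $\sigma$ to
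${\mathcal Z}(\Chat)$. The function $u_0$ lies in
$W^{1,2}_0(\Omega_+)$, and so $du_0$, extended by zero, is the
projection of $\sigma$ to ${\mathcal B}(\Omega)$. Therefore, the
projection of $\sigma$ to $W$ is $d(u_1-u_0)$. Integrating by parts, we
see that its $dz$-coefficient at $z\in\Omega_+$ is
\[ 2\int\partial_z\partial_\zeta k(z,\zeta)\,\eta(\zeta)\,dm(\zeta). \]
The same projection is $\sum\langle\sigma,e_n\rangle e_n$, where
$\langle\sigma,e_n\rangle=2\int\eta\,\overline{b_n}\,dm$. For fixed $z$,
the series in (\ref{offdiagonal}) converges locally uniformly in
$\zeta$, by the first assertion. Thus, the two sides of
(\ref{offdiagonal}) are continuous functions of $\zeta$ with the same
integral against every $\eta$, and so they agree.
\end{proof}

We can now compute the renormalized volume.

\begin{proposition}\label{formula}
For all $X$ and $Y$,
\[ V(X,Y)=3\pi\,\tr\log\frac{1+A_{XY}}2
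=6\pi\int_0^{g-1}\log\cosh r_{XY}(t)\,dt. \]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{formula}]
The second equality is Lemma \ref{symmetry}. Set
$L(X,Y)=\tr\log\frac12(1+A_{XY})$. Both $V$ and $L$ vanish when $X=Y$,
and any two complex structures are joined by a smooth path. So, it
suffices to show that $V(X_t,Y)$ and $3\pi L(X_t,Y)$ have the same
derivative at $t=0$, for every path $X_t$ as in Theorem \ref{variation}.

Let $z$ be the coordinate on $\Omega_+=(\widetilde S,X)$. In the complex
structure with Beltrami coefficient $\nu$, the $(1,0)$-forms are the
multiples of $dz+\nu\,d\bar z$, and the energy of
$\alpha=a\,dz+b\,d\bar z$ is
\[ 2\int_{\Omega_+}\frac{|a-\bar\nu b|^2+|b-\nu a|^2}{1-|\nu|^2}\,dm. \]
Hence, $E_{X_t}(\alpha)=\int B_t\alpha\wedge*\overline\alpha$, where $*$
is the Hodge star of $X$ and $B_t$ is a smooth path of positive
invariant fields with $B_0=1$. Its derivative $\dot B$ at $t=0$
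satisfies
\begin{equation}\label{energy}
\dot B\alpha\wedge*\overline\alpha=-8\re(\mu a\bar b)\,dm.
\end{equation}

Write the compression of $B_t$ to
${\mathcal Z}={\mathcal H}_X\oplus{\mathcal B}$ in blocks $B_t^{ij}$.
The Hodge norm of a class is obtained by minimizing energy over a coset
of $\mathcal B$. So, $q_{X_t}$ is represented on ${\mathcal H}_X$ by the
operator
\[ B_t^{11}-B_t^{12}(B_t^{22})^{-1}B_t^{21}. \]
This is smooth in $t$ in the operator norm. As $B_0^{12}$ and $B_0^{21}$
vanish, its derivative at $t=0$ is $\dot B^{11}$. In other words, the
derivative $\dot q$ of $q_{X_t}$ is given by integrating (\ref{energy})
over $\Omega_+$, with $\alpha$ the $X$-harmonic representative.

It follows that $A_t=A_{X_tY}$ is a smooth path of positive invertible
operators on $(H,q_Y)$. The usual formula for the derivative of a
logarithmic determinant (see Fuglede and Kadison \cite{fuglede-kadison})
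gives
\[ \frac{d}{dt}\Big|_{t=0}L(X_t,Y)=\tr T,\qquad
\hbox{where}\quad T=(1+A_0)^{-1}\dot A. \]
Now, $(q_X+q_Y)(u,Tv)=q_Y(u,\dot Av)=\dot q(u,v)$. Therefore, the
isometry of Lemma \ref{gluing} carries $T$ to the compression to $W$ of
the field which equals $\dot B$ on $\Omega_+$ and zero on $\Omega_-$.
Let $F_+$ be a relatively compact fundamental domain for $\Gamma$ in
$\Omega_+$. Lemmas \ref{local} and \ref{kernel} show that
\[ \tr T=-8\re\int_{F_+}\mu\sum_na_n\overline{b_n}\,dm
=-\frac1{3\pi}\re\int_{F_+}\mu\,\Sw h\,dm
=\frac1{3\pi}\re\int_X\phi\,\mu\;dx\,dy. \]
Comparing with Theorem \ref{variation} completes the proof.
\end{proof}

In particular, we recover the following result of Bridgeman, Brock and
Bromberg \cite{bbb}.

\begin{corollary}\label{positive}
We have $V(X,Y)=V(Y,X)\ge0$, with equality to zero only if $X=Y$ in
$\T$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{positive}]
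Symmetry and non-negativity follow from Proposition \ref{formula} and
Lemma \ref{symmetry}. If $V(X,Y)=0$, then $X$ minimizes $V(\cdot,Y)$,
and so $\phi=0$ by Theorem \ref{variation}. Then $\Omega_+$ is a round
disk and $\Gamma$ is Fuchsian, so that $X=Y$ in $\T$.
\end{proof}

\noindent
{\bf Remarks:} (1) The factor $6\pi$ in Proposition \ref{formula} is the
one which relates the volume of a hyperbolic $3$-manifold to its
$L^2$-torsion; see L\"uck \cite[Chapter 4]{luck}.

(2) The interval of integration has length $g-1=c/6\pi$. So, the
proposition says that $V(X,Y)/c$ is the {\em average} of
$\log\cosh r_{XY}$ over $(0,g-1)$. This is the form in which we use it.

\section{The triangle inequality}
\label{triangle}

In this section, we prove our main theorem. We need an inequality for
operators and an inequality for real numbers.

Let $a$ be an element of a von Neumann algebra with a finite, faithful,
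normal trace. Its {\em singular numbers} $s_t(a)$, for $0<t<\tr 1$, form
the non-increasing function whose distribution is the spectral
distribution of $|a|=(a^*a)^{1/2}$. The following extension of the
inequalities of Weyl and Horn is part of Theorem 4.2 of Fack and Kosaki
\cite{fack-kosaki}.

\begin{theorem}\label{horn}
Let $f$ be a continuous non-decreasing function on $[0,\infty)$ such
that $f(0)=0$ and $x\mapsto f(e^x)$ is convex. Then, for all elements
$a$ and $b$ of the algebra and all $0<\tau\le\tr 1$,
\[ \int_0^\tau f\bigl(s_t(ab)\bigr)\,dt\le
\int_0^\tau f\bigl(s_t(a)s_t(b)\bigr)\,dt. \]
\end{theorem}

Set $\Phi(x)=\log\cosh x$, which is an increasing homeomorphism of
$[0,\infty)$. For $u,v\ge0$, define
\[ M(u,v)=u+v+\log\Bigl(1+\sqrt{(1-e^{-2u})(1-e^{-2v})}\Bigr). \]

\begin{lemma}\label{concave}
For all $x,y\ge0$, we have $\Phi(x+y)=M(\Phi(x),\Phi(y))$. The function
$M$ is concave on $[0,\infty)^2$.
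\end{lemma}

\begin{proof}[Proof of Lemma \ref{concave}]
The identity follows from
\[ \cosh(x+y)=\cosh x\cosh y\,(1+\tanh x\tanh y)
\quad\hbox{and}\quad \tanh^2x=1-e^{-2\Phi(x)}. \]
The function $1-e^{-2u}$ is concave and non-negative. The geometric mean
of two non-negative numbers is jointly concave and is non-decreasing in
each of them, and $\log(1+x)$ is concave and increasing. So, their
composition is concave, and hence so is $M$.
\end{proof}

The use of concavity to prove a triangle inequality for a non-linear
mean is classical; see Hardy, Littlewood and P\'olya
\cite[\S3.16]{hlp}. Together with Proposition \ref{formula}, it gives
the main result.

\begin{theorem}\label{main}
The function
\[ d_V(X,Y)=c\,\arccosh\bigl(e^{V(X,Y)/c}\bigr) \]
is a metric on $\T$, invariant under the mapping class group, and
$V\le d_V\le V+c\log 2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
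By Corollary \ref{positive}, $d_V$ is well-defined and symmetric, and it
vanishes exactly on the diagonal. It is invariant because $V$ is. By
definition, $V/c=\Phi(d_V/c)$, so the comparison with $V$ follows from
$x-\log2\le\Phi(x)\le x$. It remains to prove the triangle inequality.

Given $X$, $Y$ and $Z$, we work in the algebra of bounded equivariant
operators on $(H,q_Y)$. Let $a=A_{XY}^{1/2}$ and $b=A_{YZ}^{1/2}$. Both
are positive with respect to $q_Y$, so that, almost everywhere,
\[ s_t(a)=e^{r_{XY}(t)}\quad\hbox{and}\quad s_t(b)=e^{r_{YZ}(t)}. \]
Since $q_X(u,v)=q_Y(u,a^2v)=q_Z(u,b^2a^2v)$, we have
\[ A_{XZ}=b^2a^2=b\,(ba^2b)\,b^{-1}=b\,|ab|^2\,b^{-1}. \]
Thus, $A_{XZ}$ and $|ab|^2$ have the same moments with respect to $\tr$,
and hence the same spectral distribution. So,
$s_t(ab)=e^{r_{XZ}(t)}$.

We apply Theorem \ref{horn} with $\tau=g-1$, taking $f(x)=\Phi(\log x)$
for $x\ge1$ and $f(x)=0$ for $x\le1$. By Lemma \ref{symmetry}, all three
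distortion functions are non-negative on $(0,g-1)$, and we obtain
\[ \int_0^{g-1}\Phi(r_{XZ})\,dt\le\int_0^{g-1}\Phi(r_{XY}+r_{YZ})\,dt
=\int_0^{g-1}M\bigl(\Phi(r_{XY}),\Phi(r_{YZ})\bigr)\,dt. \]
Divide by $g-1$. Since $M$ is concave, Jensen's inequality and
Proposition \ref{formula} give
\begin{equation}\label{key}
\frac{V(X,Z)}c\le M\left(\frac{V(X,Y)}c,\frac{V(Y,Z)}c\right).
\end{equation}
By the identity in Lemma \ref{concave}, this says that
\[ \Phi\left(\frac{d_V(X,Z)}c\right)\le
\Phi\left(\frac{d_V(X,Y)+d_V(Y,Z)}c\right). \]
As $\Phi$ is increasing, the triangle inequality follows.
\end{proof}

We now return to the function $V$ itself.

\begin{corollary}\label{agol}
For all $X,Y,Z\in\T$,
\[ V(X,Z)\le V(X,Y)+V(Y,Z)+
\min\Bigl\{c\log2,\ 2\sqrt{V(X,Y)V(Y,Z)}\Bigr\}. \]
If $p>0$, then $V^p$ is a metric on $\T$ if and only if $p\le\frac12$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{agol}]
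The logarithm in the definition of $M$ is at most $\log2$. It is also at
most $2\sqrt{uv}$, since $\log(1+x)\le x$ and $1-e^{-2u}\le2u$. So, the
inequality follows from (\ref{key}). It shows that $\sqrt V$ is a
metric, and hence so is $V^p$ for $p\le\frac12$.

For the converse, we argue as Masai does for $p=1$. The function $V$ is
smooth and non-negative, so it vanishes to second order on the diagonal.
Join two distinct points by a smooth path, and subdivide its parameter
interval into $n$ equal parts. The sum of $V^p$ over consecutive
division points is $O(n^{1-2p})$. If $p>\frac12$, this tends to zero,
which contradicts the triangle inequality for $V^p$.
\end{proof}

\noindent
{\bf Remarks:} (1) Let $K_g$ be the supremum of $V(X,Z)-V(X,Y)-V(Y,Z)$
in genus $g$. Since $V$ is not a metric, $K_2>0$. The surface of genus
$g$ covers the surface of genus $2$ with degree $g-1$, and Theorem
\ref{variation} shows that lifting complex structures multiplies $V$ by
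the degree. Therefore,
\[ (g-1)K_2\le K_g\le 6\pi(g-1)\log2, \]
and the additive error in Corollary \ref{agol} has the optimal order in
$g$. We do not know the exact value of $K_g$.

(2) The triangle inequality for $\sqrt V$ alone may also be deduced from
Proposition \ref{formula} and Theorem 6.4 of Zhang \cite{zhang}. It
gives no bound on $K_g$, since it allows $V(X,Z)$ to be twice as large
as $V(X,Y)+V(Y,Z)$.

\section{Volumes and Weil-Petersson distance}
\label{applications}

In this section, we apply Theorem \ref{main} to convex cores, to mapping
tori, and to the Weil-Petersson metric.

Let $V_C(X,Y)$ be the volume of the convex core of $Q(X,Y)$, and let
$\ell$ be the length of its bending lamination. Refining work of
Schlenker \cite{schlenker}, Bridgeman, Brock and Bromberg
\cite[\S\S2.6 and 3]{bbb} show that $V_C-\frac12\ell\le V\le V_C$. They
also reprove the bound $\ell\le12\pi|\chi(S)|$ of Bridgeman and Canary.
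Hence,
\begin{equation}\label{core}
V_C-2c\le V\le V_C.
\end{equation}
Recall also that Masai's distance \cite{masai} is given by
\[ d_R(X,Y)=\sup_{Z\in\T}\bigl(V(X,Z)-V(Y,Z)\bigr). \]

\begin{corollary}\label{coarse}
We have $|V_C-d_V|\le 2c$ and $V\le d_R\le d_V\le V+c\log 2$. For all
$X,Y,Z\in\T$,
\[ V_C(X,Z)\le V_C(X,Y)+V_C(Y,Z)+(2+\log2)\,c. \]
\end{corollary}

\begin{proof}[Proof of Corollary \ref{coarse}]
The assertions about $V_C$ follow from (\ref{core}), Theorem \ref{main}
and Corollary \ref{agol}. Taking $Z=Y$ shows that $V\le d_R$. Since
$\Phi$ is $1$-Lipschitz,
\[ V(X,Z)-V(Y,Z)\le|d_V(X,Z)-d_V(Y,Z)|\le d_V(X,Y) \]
for every $Z$, and so $d_R\le d_V$.
\end{proof}

Let $\psi$ be a pseudo-Anosov mapping class. Brock and Bromberg
\cite[Theorem 1.1]{brock-bromberg} and Kojima and McShane \cite{km}
proved that, for fixed $X$ and $\psi$, the difference
$V_C(\psi^{-n}X,\psi^nX)-2n\vol(M_\psi)$ is bounded in $n$. Masai
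\cite{masai} showed that $\vol(M_\psi)$ is the translation length of
$\psi$ for $d_R$. The same holds for $d_V$, and this gives a lower bound
whose error is independent of both $X$ and $\psi$.

\begin{corollary}\label{tori}
If $\psi$ is pseudo-Anosov and $X\in\T$, then
\[ \vol(M_\psi)=\lim_{n\to\infty}\frac{d_V(X,\psi^nX)}n
=\inf_{n\ge1}\frac{d_V(X,\psi^nX)}n. \]
In particular, for every $n\ge1$,
\[ V_C(X,\psi^nX)\ge V(X,\psi^nX)\ge n\vol(M_\psi)-c\log2. \]
\end{corollary}

\begin{proof}[Proof of Corollary \ref{tori}]
Since $d_V$ is an invariant metric, the sequence $d_V(X,\psi^nX)$ is
subadditive, so the limit exists and equals the infimum. We compute it
along even $n$, using $|V_C-d_V|\le2c$ and the theorem just quoted. The
last assertion follows from $d_V\le V+c\log2$ and (\ref{core}).
\end{proof}

Finally, we consider the Weil-Petersson metric. We normalize it as in
\cite{brock-bromberg}, so that $\|\mu\|_\WP$ is the $L^2$-norm of a
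harmonic Beltrami differential $\mu$ with respect to hyperbolic area.

\begin{corollary}\label{wp}
We have $d_V\le\sqrt{3\pi(g-1)}\,d_\WP$. Consequently,
\[ V\le c\log\cosh\frac{d_\WP}{\sqrt{2c}}
\le\min\Bigl\{\tfrac14d_\WP^2,\ \sqrt{3\pi(g-1)}\,d_\WP\Bigr\}, \]
and the constant $\frac14$ is sharp.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{wp}]
The Hessian of $V$ along the diagonal is known
\cite{tt-liouville,ks}; we recall the computation in order to fix the
constant. Uniformize $X$ by the upper half-plane, and let
$\mu=y^2\overline\varphi$, where $\varphi$ is a holomorphic quadratic
differential on $X$. Let $X_t$ have Beltrami coefficient $t\mu$, and set
$v(s,t)=V(X_s,X_t)$. By the theorem of Ahlfors and Weill \cite{aw}, the
differential $\phi$ associated to $Q(X,X_t)$ is $-t\varphi/2$ for small
$t$. So, Theorem \ref{variation} gives
\[ v_{st}(0,0)=-\tfrac12\|\mu\|_\WP^2. \]
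Since $v_s(t,t)=0$ for all $t$, we have $v_{ss}(0,0)=-v_{st}(0,0)$.
Thus, along any smooth path $\gamma:[0,1]\to\T$,
\[ V(\gamma(t+\epsilon),\gamma(t))
=\tfrac14\epsilon^2\|\gamma'(t)\|_\WP^2+O(\epsilon^3), \]
uniformly in $t$. This shows that the constant $\frac14$ cannot be
lowered.

As $V\to0$, we have $d_V=(1+o(1))\sqrt{2cV}$. Subdividing $\gamma$ and
applying the triangle inequality, we find that
$d_V(\gamma(0),\gamma(1))$ is at most $\sqrt{c/2}=\sqrt{3\pi(g-1)}$
times the Weil-Petersson length of $\gamma$. This proves the first
inequality. The others follow from $V=c\,\Phi(d_V/c)$ and
$\Phi(x)\le\min\{x^2/2,x\}$.
\end{proof}

\noindent
{\bf Remark:} Corollaries \ref{tori} and \ref{wp} bound $\vol(M_\psi)$
by the Weil-Petersson translation length of $\psi$, with a smaller
constant than the one in \cite{brock-bromberg}. For mapping tori, that
constant has already been improved by Rudd \cite{rudd} using scalar
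curvature, and we make no claim to improve on his bound.

\end{document}
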